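# The real parts of Ginibre eigenvalues and the exact solution of the half-plane Coulomb gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the real parts of the eigenvalues of a complex or quaternion (elliptic) Ginibre matrix are distributed exactly as GUE or GSE eigenvalues plus independent Gaussians. For real matrices they are GOE eigenvalues moved by Brownian motions that stick together in pairs. A deterministic counterpart reduces planar equilibrium problems with potential $U(x)+y^2/q$ to problems on the line. We use these results to solve the Coulomb gas in a half-plane for every position of the wall, to show that both of its phase transitions have order $7/2$, and to compute the left tail of the rightmost eigenvalue. In particular, an $N\times N$ Ginibre matrix is stable with probability $\exp(-0.07738\ldots\,\beta N^2+O(N\log N))$, with the constant in closed form.

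## 1. Introduction

A linear system $\dot x=(A-a)x$ is stable when all eigenvalues of $A$ have real part below $a$. Following May [M], one asks how likely this is for a large random matrix $A$. For Gaussian Hermitian matrices, Dean and Majumdar [DM] computed the exponential rate; at $a=0$ the probability is $3^{-\beta N^2/4+o(N^2)}$.

For Ginibre matrices, the large deviation principles of [PH, BZ] lead to a free boundary problem: find the equilibrium measure of the planar Coulomb gas confined to a half-plane. This is a principal motivation for the recent work on gases in half-spaces. The best previous results known to us are as follows.

- **The constrained gas.** Armstrong, Serfaty and Zeitouni [ASZ] proved that the minimiser consists of a uniform part and a part on the wall. They identified it when it lies entirely on the wall, which happens exactly for $a\le-\sqrt2$. The threshold for full confinement was found for Coulomb gases in all dimensions by Byun, Forrester, Majumdar and Schehr [BFMS] and Frank, Ivanisvili and Torres-Latorre [FIT], and for Riesz gases by Byun, Lee and Yoo [BLY]. In the plane, the intermediate phase $-\sqrt2<a<1$, which contains the case $a=0$, was understood only qualitatively and numerically.
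- **The rightmost eigenvalue.** Its Gumbel fluctuations [Be, CESX] and its right tail [XZ, BLO] are known. The left-tail rate function had not been computed in the intermediate phase. Ben Arous, Fyodorov and Khoruzhenko [BFK] single out the law of the $k$-th largest real part for real matrices, even for $k=1$, as a very challenging open problem.
- **Exact structure.** Kostlan [K] described the moduli of complex Ginibre eigenvalues by independent variables. Bothner and Little [BL] found integrable formulas for local limits of the real parts at weak non-Hermiticity. The bulk and edge limits of the real eigenvalues of real Ginibre matrices agree with annihilating Brownian motions [TZ, PTZ].

We identify the joint law of all the real parts for every $N$ and in all three symmetry classes (Theorem 1). We solve the half-plane problem in every phase (Theorems 2 and 3). We then obtain the left tail, from distance $N^{-1/2}$ from the edge to macroscopic distances (Theorem 4). Our methods are specific to the logarithmic interaction in the plane, and we make no claim about other Riesz gases.

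## 2. Results

Fix $\tau\in(-1,1)$ and put
$$p=1+\tau,\qquad q=1-\tau,\qquad \kappa=p/q,\qquad Q(x+iy)=\frac{x^2}{p}+\frac{y^2}{q}.$$
Let $A$ be an $N\times N$ real, complex or quaternion matrix ($\beta=1,2,4$) with density proportional to
$$\exp\Big\{-\frac{\beta N}{2}\Big(\frac1p\Big\|\frac{A+A^*}2\Big\|^2+\frac1q\Big\|\frac{A-A^*}2\Big\|^2\Big)\Big\},$$
where $\|\cdot\|^2$ is the sum of the squared moduli of the entries. The case $\tau=0$ is the Ginibre ensemble. Let $z_1,\dots,z_N$ be the eigenvalues; for $\beta=4$ take one from each conjugate pair.

Write $\Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)$. Let $\lambda_1,\dots,\lambda_N$ be GOE, GUE or GSE eigenvalues, with density proportional to $|\Delta(\lambda)|^\beta e^{-\beta N\sum\lambda_j^2/4}$. Let $B_1,\dots,B_N$ be standard Brownian motions, independent of each other and of $\lambda$.

We define *pairing Brownian motions* $\xi_j(t)$, with $\xi_j(0)=\lambda_j$, as follows. All particles are initially single, and a single particle obeys $d\xi_j=dB_j$. When two single particles $i,j$ meet, they form a pair forever, and $d\xi_i=d\xi_j=\frac12(dB_i+dB_j)$. Pairs pass through all other particles.

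**Theorem 1 (law of the real parts).** *Let $N\ge1$ and $T=2/(\beta\kappa N)$. The following are identities in law between multisets.*

*(a) For $\beta=2,4$:* $\ \{\frac2p\operatorname{Re}z_j\}\overset{d}{=}\{\lambda_j+B_j(T)\}$.

*(b) For $\beta=1$:* $\ \{\frac2p\operatorname{Re}z_j\}\overset{d}{=}\{\xi_j(T)\}$, *with real eigenvalues corresponding to single particles and conjugate pairs to pairs.*

In particular, for every $N$ the real eigenvalues of a real Ginibre matrix are annihilating Brownian motions started from the GOE. The case $\beta=2$ is a many-particle form of the classical fact that a marginal of a Husimi function is a Gaussian smoothing of the position density.

For a potential $V$ on $\mathbb C$ or $\mathbb R$, write
$$I_V(\mu)=-\iint\log|z-w|\,d\mu(z)\,d\mu(w)+\int V\,d\mu .$$
Its minimiser among probability measures is the equilibrium measure.

**Theorem 2 (reduction to the line).** *Let $q>0$. Let $U:\mathbb R\to(-\infty,\infty]$ be lower semicontinuous, not identically $\infty$, and satisfy $U(x)\ge\varepsilon x^2-C$ for some $\varepsilon>0$. Put*
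$$V(x+iy)=U(x)+\frac{y^2}{q},\qquad W(\lambda)=\min_x\Big[U(x)+\frac{(x-\lambda)^2}{q}\Big],$$
*and let $X(\lambda)$ be the minimising $x$, which is unique for a.e. $\lambda$.*

*Then the equilibrium measure $\sigma$ of $W$ on $\mathbb R$ has a bounded density $\rho$. The equilibrium measure of $V$ on $\mathbb C$ is the image of*
$$\frac1{2\pi q}\,\mathbf 1\{|y|<q\pi\rho(\lambda)\}\,d\lambda\,dy\qquad\text{under}\qquad(\lambda,y)\mapsto X(\lambda)+iy .$$
*Moreover, $\min I_V=\min I_W$.*

Now let $\mu_a$ minimise $I_Q$ among probability measures on $\{\operatorname{Re}z\le a\}$. For $\tau=0$ this is the case $d=2$, $s=0$ of [BLY], with the sign of $a$ reversed. Put
$$b=\frac{2a}p,\qquad b_c=-2\sqrt{1+\kappa},\qquad\alpha=\frac\kappa\pi,\qquad \Psi(b)=I_Q(\mu_a)-\min I_Q .$$
We parametrise $b\in[b_c,2]$ by $\varphi\in[0,\pi]$ through
$$D=1+\alpha(\varphi-\sin\varphi\cos\varphi),\quad r=\frac2{\sqrt D},\quad m=-\alpha r(\sin\varphi-\varphi\cos\varphi),\quad b=m+r\cos\varphi. \tag{1}$$

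**Theorem 3 (the half-plane gas).** *The map $\varphi\mapsto b$ is a decreasing bijection onto $[b_c,2]$. For every $a$,*
$$\mu_a=\frac{\mathbf 1\{x<a,\ |y|<q\pi\rho(2x/p)\}}{\pi pq}\,dx\,dy+\delta_a(dx)\,\frac{\big|\{\lambda>b:\ q\pi\rho(\lambda)>|y|\}\big|}{2\pi q}\,dy ,$$
*where $\rho$ and $\Psi$ are as follows.*

*(i) If $b\ge2$, then $\rho$ is the semicircle density on $[-2,2]$ and $\Psi=0$.*

*(ii) If $b_c<b<2$, then $\rho$ is supported on $[m-r,m+r]$, and for $0\le\theta\le\pi$,*
$$\rho(m+r\cos\theta)=\frac r{2\pi}\Big[(1+\alpha\varphi)\sin\theta+\alpha(\cos\theta-\cos\varphi)\log\Big|\frac{\sin\frac{\theta+\varphi}2}{\sin\frac{\theta-\varphi}2}\Big|\Big], \tag{2}$$
$$\Psi(b)=\frac12\log D+\frac{5bm}{12}+\frac{b^2}{12}\Big(1-\frac1D\Big). \tag{3}$$

*(iii) If $b\le b_c$, then $\rho$ is the semicircle density with centre $\kappa b/(1+\kappa)$ and radius $2/\sqrt{1+\kappa}$, and $\Psi$ equals $\Psi_c(b):=\frac12\log(1+\kappa)+\frac{\kappa b^2}{2(1+\kappa)}$.*

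*Both transitions have order $7/2$:*
$$\Psi(b)\sim\frac{8\kappa}{105\pi}(2-b)^{7/2}\quad(b\uparrow2),\qquad \Psi(b)-\Psi_c(b)\sim-\frac{8\kappa\,(b-b_c)^{7/2}}{105\pi(1+\kappa)^{11/4}}\quad(b\downarrow b_c).$$

For Hermitian matrices and for circular walls, the transition at first contact has order three instead [DM, CFLV].

Let $\Phi$ be the standard normal distribution function, and let $\omega=\int_b^\infty\rho$ be the mass on the wall. Put $\gamma=\frac12$ if $\beta=1$ and $\gamma=1$ if $\beta=2,4$, and put $c_\beta=\sqrt{\beta\kappa/(2\gamma)}$.

**Theorem 4 (left tail).** *Let $\beta\in\{1,2,4\}$ and $P_N=\mathbb P(\max_j\operatorname{Re}z_j\le pb/2)$.*

*(a) For fixed $b<2$,*
$$\log P_N=-\frac\beta2\Psi(b)N^2-\frac{\gamma\omega}2N\log N+C_1N+o(N),$$
$$C_1=\Big(\frac\beta2-1\Big)\Big(\int\rho\log\rho+\log2\pi-\frac12\Big)-\gamma\int_b^\infty\log\big(\sqrt{2\pi}\,c_\beta(\lambda-b)\big)\rho(\lambda)\,d\lambda .$$

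*(b) If $b\to2$ and $\sqrt N(2-b)\to\infty$, then*
$$\log P_N\sim-\frac{4\beta\kappa}{105\pi}N^2(2-b)^{7/2}.$$

*(c) If $b=2+t/\sqrt N$ with $t\in\mathbb R$ fixed, then*
$$\log P_N\sim N^{1/4}\,\frac\gamma\pi\int_0^\infty\sqrt s\,\log\Phi\big(c_\beta(t+s)\big)\,ds .$$

For $\tau=0$ and $b=0$, equation (1) says that $\chi=\pi+\varphi$ solves $\tan\chi=\chi$. Then $D=\chi^3/(\pi(1+\chi^2))$ and $\Psi(0)=\frac12\log D$. This gives the non-Hermitian counterpart of the Dean–Majumdar constant.

**Corollary.** *Let $\chi=4.4934\ldots$ be the first positive root of $\tan\chi=\chi$. The probability that all eigenvalues of a Ginibre matrix have negative real part is*
$$\Big(\frac{\chi^3}{\pi(1+\chi^2)}\Big)^{-\beta N^2/4+O(N\log N)}.$$

## 3. Proof of Theorem 1

We use the identity
$$\frac{x^2}p+\frac{(x-\lambda)^2}q=\frac{\lambda^2}2+\frac\kappa2\Big(\frac{2x}p-\lambda\Big)^2 \tag{4}$$
and the fact that the Vandermonde polynomial $\Delta$ is harmonic.

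### 3.1 Complex and quaternion matrices

The eigenvalue density (see [BF]) is proportional to $\mathcal D(z)\,e^{-\frac{\beta N}2\sum Q(z_j)}$, where
$$\mathcal D=|\Delta(z)|^2\quad(\beta=2),\qquad\mathcal D=\prod_j|z_j-\bar z_j|^2\prod_{i<j}|z_i-z_j|^2|z_i-\bar z_j|^2\quad(\beta=4).$$
To integrate out the imaginary parts we must compute $\mathbb E\,\mathcal D(x+iy)$, where $y$ has independent $N(0,s)$ coordinates and $s=q/(\beta N)$.

For $\beta=2$ let $F(x,u)=\Delta(x+u)\Delta(x-u)$, so that $\mathcal D(x+iy)=F(x,iy)$.

For $\beta=4$ let
$$F_0(x,u)=\Delta(x_1-u_1,x_1+u_1,\dots,x_N-u_N,x_N+u_N),\qquad F=\partial_{u_1}\cdots\partial_{u_N}F_0 .$$
Then $\mathcal D(x+iy)$ is a constant times $y_1\cdots y_NF_0(x,iy)$. By Gaussian integration by parts, $\mathbb E\,\mathcal D(x+iy)$ is a constant times $\mathbb EF(x,iy)$.

In both cases $F$ is a harmonic polynomial on $\mathbb R^{2N}$, and $F(x,0)$ is a nonzero constant times $\Delta(x)^\beta$. Hence
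$$\mathbb EF(x,iy)=e^{-\frac s2\nabla_u^2}F\big|_{u=0}=e^{\frac s2\nabla_x^2}F\big|_{u=0}=\text{const}\cdot\mathbb E\,\Delta(x+y)^\beta .$$
The real parts therefore have density proportional to
$$\int_{\mathbb R^N}\Delta(\lambda)^\beta\exp\Big\{-\frac{\beta N}2\sum_j\Big[\frac{x_j^2}p+\frac{(x_j-\lambda_j)^2}q\Big]\Big\}\,d\lambda .$$
Now (4) gives (a).

### 3.2 Real matrices

Consider $k$ real eigenvalues $x_1<\dots<x_k$ and $l$ conjugate pairs $u_j\pm iy_j$, with $y_j>0$ and $k+2l=N$. By [LSo, E] their density is
$$C\,\frac{2^l}{l!}\,|\Delta(z)|\,e^{-\frac N{2p}\sum_{j=1}^Nz_j^2}\prod_{j=1}^l\operatorname{erfc}\Big(\sqrt{\tfrac{2N}{pq}}\,y_j\Big),$$
where $C$ does not depend on $l$.

Multiply the eigenvalues by $\sqrt{2N}/p$ and the particle positions by $\sqrt{N/2}$. The particles then start from a density $F\propto\Delta(\lambda)e^{-|\lambda|^2/2}$ on $\{\lambda_1<\dots<\lambda_N\}$ and run for time $t=1/\kappa$. The eigenvalue density becomes
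$$C'\,\frac{2^l}{l!}\,|\Delta(z)|\,e^{-\sum z_j^2/(2(1+t))}\prod_{j=1}^l\operatorname{erfc}(y_j/\sqrt t). \tag{5}$$

Let $\mathsf P_s=e^{s\nabla^2/2}$ be the heat semigroup. For an antisymmetric Schwartz function $f$ of two variables, set
$$(\mathsf K_sf)(u)=e^{(t-s)\partial_u^2/4}\Big[\tfrac12\partial_v(\mathsf P_sf)(u-v,u+v)\big|_{v=0}\Big],\qquad\mathsf K=\int_0^t\mathsf K_s\,ds .$$

**Claim.** Start the pairing motions from the possibly signed density $F$ on the ordered chamber, where $F$ is any antisymmetric Schwartz function. On the event of exactly $l$ pairings by time $t$, the pairing times $s_1<\dots<s_l$, the final ordered positions $x$ of the singles, and the final positions $u_1,\dots,u_l$ of the pairs have joint density
$$\big(\mathsf P_t^{\otimes k}\otimes\mathsf K_{s_1}\otimes\dots\otimes\mathsf K_{s_l}\big)F\,(x,u).$$

*Proof.* By the reflection principle, the density before the first collision is $\mathsf P_sF$. This covers $l=0$.

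The first collision has density equal to the flux through the boundary of the chamber. On the face $\lambda_i=\lambda_{i+1}=u$, with remaining coordinates $\lambda'$, this flux is
$$\tfrac12\partial_v(\mathsf P_sF)(\dots,u-v,u+v,\dots)\big|_{v=0}\,ds\,du\,d\lambda' .$$
Moving two adjacent variables past the others is an even permutation. So the $N-1$ faces combine into one formula, with $u\in\mathbb R$ and $\lambda'$ ordered, and this formula is antisymmetric and Schwartz in $\lambda'$.

After the collision, the pair diffuses with generator $\partial_u^2/4$, independently of the other particles. The strong Markov property and induction on $N$ finish the proof. ∎

The function $F$ is invariant under exchanging two blocks of two variables. If we integrate over the times and label the pairs at random, the density therefore becomes
$$\frac1{l!}\big(\mathsf P_t^{\otimes k}\otimes\mathsf K^{\otimes l}\big)F. \tag{6}$$

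Next we show that
$$(\mathsf Kf)(u)=-2i\int_0^\infty(\mathsf P_tf)(u-iy,u+iy)\operatorname{erfc}(y/\sqrt t)\,dy. \tag{7}$$
Take first $f(u-v,u+v)=e^{i\eta u}\sin(\nu v)$, on which $\mathsf P_s$ acts as multiplication by $e^{-s(\eta^2+\nu^2)/4}$. Integration by parts gives
$$\int_0^\infty\sinh(\nu y)\operatorname{erfc}(y/\sqrt t)\,dy=\frac{e^{t\nu^2/4}-1}\nu .$$
So both sides of (7) equal $\frac2\nu(1-e^{-t\nu^2/4})\,e^{i\eta u-t\eta^2/4}$. Fourier inversion gives the general case. Fubini's theorem applies because $\sinh(\nu y)$ has constant sign in $y$ and the last expression is bounded.

Finally, take $F\propto\Delta(\lambda)e^{-|\lambda|^2/2}$. Since $\Delta$ is harmonic, $\mathsf P_tF\propto\Delta(x)e^{-\sum x_j^2/(2(1+t))}$. Also
$$(-i)^l\Delta(x,u_1-iy_1,u_1+iy_1,\dots,u_l-iy_l,u_l+iy_l)=|\Delta(z)|.$$
By (7), the density (6) is thus the integral of (5) over $y$, up to a constant independent of $l$. Both families of densities have total mass one, so they agree. ∎

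## 4. Proof of Theorem 2

Write $L_\mu(w)=\int\log|w-z|\,d\mu(z)$ and $L=L_\sigma$. In the upper half-plane $\mathbb C_+$, put
$$G(\zeta)=\int\frac{d\sigma(\lambda)}{\zeta-\lambda},\qquad Z(\zeta)=\zeta-qG(\zeta).$$
Maps of this form also describe Brown measures in free probability [HH].

**Step 1: monotonicity.** The function $W$ is finite and grows quadratically. The function $\lambda^2/2-qW(\lambda)/2$ is a supremum of affine functions, so it is convex. In particular, $W$ is continuous and a.e. differentiable. Wherever $W'(\lambda)$ exists, every minimising $x$ equals $\lambda-qW'(\lambda)/2$.

By the standard theory [ST, Ch. I], $\sigma$ has compact support, $L$ is continuous, and for some constant $\ell$,
$$W-2L\ge\ell\ \text{ on }\mathbb R,\qquad W-2L=\ell\ \text{ on }\operatorname{supp}\sigma. \tag{8}$$

Let $K(\lambda)=\lambda^2/2-qL(\lambda)$. Off the support, $K''>0$. At each point of the support, (8) shows that $K$ is touched from below by the convex function $\lambda^2/2-q(W-\ell)/2$. A continuous function with a local supporting line at every point is convex. Hence $K$ is convex, and $L'$ is bounded.

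By (8), $W'=2L'$ a.e. on the support, so $X=K'$ a.e. there. We redefine $X=K'$ off the support, which does not change the measure in the theorem.

In $\mathbb C_+$, $L$ is the Poisson integral of $L|_{\mathbb R}$. So $\operatorname{Re}G$ is the Poisson integral of $L'$, and $\operatorname{Re}Z'$ is that of the nonzero positive measure $K''$. Therefore
$$\operatorname{Re}Z'>0\quad\text{in }\mathbb C_+. \tag{9}$$
It follows that $\operatorname{Im}Z(\lambda+i\eta)$ increases with $\eta$, so it lies in $(0,1+q]$ for $\eta\le1$. Thus $G$ is bounded and $\sigma$ has a bounded density $\rho$. Almost everywhere, $Z$ has the nontangential limit $X+iY$, where $Y=q\pi\rho$.

**Step 2: the potential of the candidate.** Let $\mu$ be the image measure in the theorem. Take $w=x+iv$; by symmetry we may assume $v\ge0$. Choose $\lambda_0$ such that $X\le x$ to the left of $\lambda_0$ and $X\ge x$ to its right. We claim that
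$$2L_\mu(w)-2L(\lambda_0)\le\frac{v^2-(x-\lambda_0)^2}q. \tag{10}$$

Let $\Lambda(z)=z\log z-z$, with $\arg z\in(-\frac\pi2,\frac{3\pi}2)$. Then $\operatorname{Im}\Lambda$ extends continuously to $\mathbb C$ and is harmonic off the ray $-i[0,\infty)$. Near a nonzero point of the ray it is the minimum of two harmonic branches, and the origin is removable. So $\operatorname{Im}\Lambda$ is superharmonic on $\mathbb C$. For real $t,y$,
$$\operatorname{Im}\Lambda(t+iy)=\int_0^y\log|t+iy'|\,dy'+\pi\min(t,0). \tag{11}$$

Consider the superharmonic function on $\mathbb C_+$
$$S(\zeta)=\operatorname{Im}\big[\Lambda(Z-w)+\Lambda(Z-\bar w)-2(Z-x)\log(\zeta-\lambda_0)+2\zeta\big],\qquad Z=Z(\zeta).$$
Taylor expansion of $\Lambda$ at $\zeta-\lambda_0$ gives
$$S(\zeta)=\operatorname{Im}\frac{(x-\lambda_0)^2-v^2}\zeta+O(|\zeta|^{-2})\qquad(\zeta\to\infty). \tag{12}$$

By the choice of $\lambda_0$, we have $\min(X-x,0)=(X-x)\mathbf 1_{\lambda<\lambda_0}$. So (11) gives the boundary values
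$$S(\lambda)=\int_{-Y(\lambda)}^{Y(\lambda)}\log|X(\lambda)+iy-w|\,dy-2Y(\lambda)\log|\lambda-\lambda_0| .$$
Their integral over $\mathbb R$ is $2\pi q\,[L_\mu(w)-L(\lambda_0)]$.

We have $|S(\zeta)|\le C(1+\log_+|\zeta-\lambda_0|^{-1})$. Hence $S(\cdot+i\varepsilon)$ is bounded and superharmonic, and it dominates the Poisson integral of its boundary values. Letting $\varepsilon\to0$ by dominated convergence,
$$S(iR)\ge\frac1\pi\int\frac{R}{R^2+\lambda^2}\,S(\lambda)\,d\lambda .$$
Multiply by $R$, let $R\to\infty$, and use (12). This proves (10), with equality whenever $S$ is harmonic.

**Step 3: the case of equality.** Suppose that $Z$ has the nontangential limit $Z(\lambda_0)=X(\lambda_0)+iY(\lambda_0)$, that $x=X(\lambda_0)$, and that $0\le v\le Y(\lambda_0)$. If $Z(\zeta)=x+iv'$ for some $\zeta\in\mathbb C_+$ and $v'\le v$, then
$$\operatorname{Re}\frac{Z(\zeta)-Z(\lambda_0)}{\zeta-\lambda_0}=\frac{(v'-Y(\lambda_0))\operatorname{Im}\zeta}{|\zeta-\lambda_0|^2}\le0 .$$
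The left side is the average of $\operatorname{Re}Z'$ over a segment, so this contradicts (9). Hence $Z-w$ avoids the ray $-i[0,\infty)$. So does $Z-\bar w$, which lies in $\mathbb C_+$. Thus $S$ is harmonic, and equality holds in (10).

**Step 4: conclusion.** By (10) and (8), for every $w$,
$$V(w)-2L_\mu(w)\ \ge\ U(x)+\frac{(x-\lambda_0)^2}q-2L(\lambda_0)\ \ge\ W(\lambda_0)-2L(\lambda_0)\ \ge\ \ell .$$
By Steps 1 and 3, all three inequalities are equalities for $\mu$-a.e. $w$, with $\lambda_0$ the parameter from which $w$ arises. The compactly supported measure $\mu$ therefore has finite energy and satisfies the Euler–Lagrange conditions. It is the equilibrium measure of $V$.

Finally, $2I_V(\mu)=\ell+\int V\,d\mu$ and $2I_W(\sigma)=\ell+\int W\,d\sigma$. Since $qG=\lambda-X-iY$ on $\mathbb R$,
$$\int V\,d\mu-\int W\,d\sigma=\frac1q\int\Big(\frac{Y^2}3-(\lambda-X)^2\Big)\rho\,d\lambda=\frac q{3\pi}\operatorname{Im}\int_{\mathbb R}G^3\,d\lambda .$$
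The last integral vanishes by Cauchy's theorem. ∎

## 5. Proof of Theorem 3

Apply Theorem 2 with $U=x^2/p$ for $x\le a$ and $U=\infty$ otherwise. By (4),
$$W(\lambda)=\frac{\lambda^2}2+\frac\kappa2(\lambda-b)_+^2,\qquad X(\lambda)=\frac p2\min(\lambda,b). \tag{13}$$
This gives the stated form of $\mu_a$. Applying Theorem 2 also without the wall gives $\Psi(b)=\min I_W-\min I_{W_0}$, where $W_0=\lambda^2/2$.

It suffices to find a density $\rho$ on an interval with $2L'=W'$ there. Indeed, $W-2L$ is convex on each side of the interval, so the inequality in (8) follows. This proves (i) and (iii), because $W$ is quadratic on the stated supports.

**The parametrisation.** Write $\mathsf s=\sin\varphi$ and $\mathsf c=\cos\varphi$, and let a dot denote $d/d\varphi$. From (1),
$$\frac{\dot r}r=-\frac{\alpha\mathsf s^2}D,\qquad\frac{d}{d\varphi}\frac mr=-\alpha\varphi\mathsf s,\qquad\frac d{d\varphi}\frac br=-(1+\alpha\varphi)\mathsf s,\qquad\alpha\mathsf s^3=\mathsf cD-\frac br. \tag{14}$$
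Hence
$$\dot b=-\frac{r\mathsf s}D\big[(1+\alpha\varphi)^2-\alpha^2\mathsf s^2\big]<0\qquad(0<\varphi<\pi). \tag{15}$$
Since $b(0)=2$ and $b(\pi)=b_c$, the map $\varphi\mapsto b$ is a decreasing bijection.

**The density.** Expand
$$W'(m+r\cos\theta)=m+r\cos\theta+\kappa r(\cos\theta-\cos\varphi)_+=\sum_{n\ge0}d_n\cos n\theta .$$
Integration gives $d_0=0$, $d_1=rD=4/r$, $d_2=\frac23\alpha r\mathsf s^3$ and $d_n=O(n^{-2})$. Define $G$ off $[m-r,m+r]$ by
$$G\big(m+\tfrac r2(w+w^{-1})\big)=\tfrac12\sum_{n\ge1}d_nw^n\qquad(|w|<1).$$
Then $G(\zeta)\sim1/\zeta$ at infinity, and $\operatorname{Re}G=W'/2$ on the cut. So $G$ is the Cauchy transform of the mass-one density
$$\rho(\lambda)=\frac1{2\pi}\sum_nd_n\sin n\theta=\frac{r\sin\theta}{2\pi}\cdot\frac1\pi\int_0^\pi\frac{W'(\lambda)-W'(\lambda')}{\lambda-\lambda'}\,d\theta', \tag{16}$$
where $\lambda=m+r\cos\theta$ and $\lambda'=m+r\cos\theta'$. The difference quotient lies in $[1,1+\kappa]$. Thus $\rho\ge0$, and $\rho$ is the equilibrium density.

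To obtain (2), observe that
$$\sum_nd_nw^n=m+rw+\alpha r\Big[\frac\varphi2(w-w^{-1})+\Big(\frac{w+w^{-1}}2-\mathsf c\Big)\Big(\varphi+2\sum_{n\ge1}\frac{\sin n\varphi}nw^n\Big)\Big].$$
Indeed, both sides are analytic in the disc and continuous up to the circle, have the same real part there, and vanish at $0$. Taking imaginary parts at $w=e^{i\theta}$ gives (2).

**The energy.** By the envelope theorem, $\Psi'(b)=-\kappa\int(\lambda-b)_+\,d\sigma$. Translating $\sigma$ shows that $\int W'\,d\sigma=0$. Hence $\Psi'(b)$ equals the mean $M=\int\lambda\,d\sigma$. The expansion of $G$ at infinity and (14) give
$$M=m+\frac{d_2r^2}8=\frac13\Big[2m+b\Big(1-\frac1D\Big)\Big].$$
From (14) we also get
$$\frac d{d\varphi}(b-m)=\frac rD\,\frac d{d\varphi}\frac br,\qquad b\dot m-m\dot b=\frac{4\dot r}r .$$
Since $1/D=r^2/4$, the first identity is equivalent to $\dot M=(1-1/D)\dot b$, that is,
$$\Psi''(b)=1-\frac1D. \tag{17}$$
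The second identity then gives
$$\frac d{d\varphi}\Big[\log\frac2r+\frac{b(m+M)}4\Big]=M\dot b .$$
The bracket vanishes at $\varphi=0$, so it equals $\Psi$. This is (3).

**The transitions.** As $\varphi\to0$, (1) and (15) give $D-1\sim\frac23\alpha\varphi^3$ and $2-b\sim\varphi^2$. As $\varepsilon=\pi-\varphi\to0$, they give $1+\kappa-D\sim\frac23\alpha\varepsilon^3$ and $b-b_c\sim\sqrt{1+\kappa}\,\varepsilon^2$. Since $\Psi$ is $C^1$, integrating (17) twice yields both asymptotics. ∎

## 6. Proof of Theorem 4

Let $H(t)=-\log\Phi(-t)$. The standard Mills ratio estimates give $H'>t_+$ and $0<H''<1$ on $\mathbb R$, and $H,H',H''\le Ce^{-t^2/4}$ for $t\le0$. Put
$$h_N(\lambda)=\gamma H\big(c_\beta\sqrt N(\lambda-b)\big),\qquad\mathcal H=\sum_jh_N(\lambda_j).$$
By Theorem 1, $P_N=\mathbb E\,\Pi$. Here $\Pi$ is the conditional probability, given $\lambda$, that all particles lie in $(-\infty,b]$ at time $T$. For $\beta=2,4$ we have $\Pi=e^{-\mathcal H}$ exactly.

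### 6.1 The conditional probability for real matrices

**Lemma 5.** *Let $\beta=1$. Then $\Pi\le e^{-\mathcal H}$. If $b$ stays bounded, $N$ is large and $\max|\lambda_j|\le N^{1/3}$, then*
$$\Pi\ge\exp\Big\{-\mathcal H-C\log N\,\big(\log N+\sqrt N(\lambda_{\max}-b)_+\big)\Big\}.$$

*Proof.* For $T'>T$ and $b'\in\mathbb R$, let
$$g(x,t)=H\Big((x-b')\sqrt{2/(T'-t)}\Big).$$
Then $g_t+\frac14(g_{xx}-g_x^2)=0$. Put $S_t=\frac12\sum_jg(\xi_j(t),t)$. Paired particles have quadratic variation $dt/2$ and single particles have $dt$. Itô's formula gives
$$S_T-S_0=M_T+\tfrac12\langle M\rangle_T+\Gamma,$$
where
$$M_t=\frac12\sum_j\int_0^tg_x(\xi_j,s)\,dB_j,\qquad\Gamma=\frac18\int_0^T\sum_{j\text{ single}}g_{xx}(\xi_j,t)\,dt\ \ge0 .$$

Since $g_x$ has linear growth, Beneš's criterion shows that $d\mathbb Q=e^{-M_T-\langle M\rangle_T/2}\,d\mathbb P$ defines a probability measure. With $E=\{\max_j\xi_j(T)\le b\}$,
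$$\Pi=e^{-S_0}\,\mathbb E_{\mathbb Q}\big[\mathbf 1_E\,e^{S_T-\Gamma}\big]. \tag{18}$$
If $b'>b$ and $T'\downarrow T$, then $S_T\to0$ uniformly on $E$. Letting $b'\downarrow b$ afterwards gives the upper bound.

For the lower bound take $T'=T+N^{-10}$ and $b'=b-N^{-3}$. Then $S_0=\mathcal H+o(1)$ and $S_T\ge0$. Under $\mathbb Q$, every particle has drift $-g_x/2$. This drift is nonincreasing in $x$ and is at most $-(x-b')_+/(T'-t)$.

*The event $E$ is likely under $\mathbb Q$.* The process $\eta_t=(\xi_j(t)-b')/(T'-t)$ has nonpositive drift when it is positive. By Itô's formula,
$$\mathbb E_{\mathbb Q}(\eta_T)_+^2\le(\eta_0)_+^2+\int_0^T\frac{dt}{(T'-t)^2}\le2N^{10}.$$
Thus $\mathbb E_{\mathbb Q}(\xi_j(T)-b')_+^2\le2N^{-10}$. Chebyshev's inequality and a union bound give $\mathbb Q(E)\ge1-2N^{-3}$.

*The size of $\Gamma$.* Let $d=N^{-1/2}\log N$. The drift is negative and $T=O(1/N)$. So with $\mathbb Q$-probability $1-o(1)$, no particle starting below $b-2d$ reaches $b-d$. On that event these particles contribute $o(1)$ to $\Gamma$, by the bound on $H''$.

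The other particles start in an interval of length $d'=(\lambda_{\max}-b)_++2d$. The singles are annihilating diffusions, so they can be realised as the clusters of odd size in the corresponding coalescing system.

In that system, the gap between two neighbours is dominated by a Brownian motion of variance $2t$, because the drift is nonincreasing. Neighbours at initial distance $e$ have therefore not met by time $t$ with probability at most $e/\sqrt{\pi t}$. Summing over neighbours, the expected number of singles at time $t$ that started in our interval is at most $1+d'/\sqrt{\pi t}$.

Since $g_{xx}\le2/(T'-t)$, their expected contribution to $\Gamma$ is at most
$$\frac14\int_0^T\Big(1+\frac{d'}{\sqrt{\pi t}}\Big)\frac{dt}{T'-t}\le C(1+\sqrt N\,d')\log N .$$
Markov's inequality and (18) complete the proof. ∎

### 6.2 Proof of (a)

Let $W$ be as in (13). Put
$$\mathcal Z_W=\int_{\mathbb R^N}|\Delta(\lambda)|^\beta e^{-\frac{\beta N}2\sum W(\lambda_j)}\,d\lambda,$$
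and let $\mathbb P_W$ be the corresponding Gibbs measure.

We use the following case of a theorem of Leblé and Serfaty [LeS, Corollary 1.1]. Suppose that $W$ is continuous with quadratic growth. Suppose that its equilibrium density $\rho$ is Hölder continuous, is supported on an interval and positive inside it, and near each endpoint is a smooth positive multiple of the square root of the distance. Then
$$\log\mathcal Z_W=-\frac\beta2N^2\min I_W+\frac\beta2N\log N-C(\beta)N+\Big(\frac\beta2-1\Big)N\int\rho\log\rho+o(N), \tag{19}$$
where $C(\beta)$ does not depend on $W$. The hypotheses hold for $W_0$, and for our $W$ by Theorem 3 and (16).

Write $h_N=\frac{\beta N}2(W-W_0)+f_N$, where
$$f_N(\lambda)=\gamma R\big(c_\beta\sqrt N(\lambda-b)\big),\qquad R(t)=H(t)-\tfrac12t_+^2 .$$
Then
$$P_N=\frac{\mathcal Z_W}{\mathcal Z_{W_0}}\;\mathbb E_W\Big[\Pi e^{\mathcal H}\,e^{-\sum f_N(\lambda_j)}\Big]. \tag{20}$$
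The function $R$ is positive and increasing, and $R(t)-\mathbf 1_{t>0}\log(\sqrt{2\pi}\,t)$ is integrable on $\mathbb R$. Since $\rho$ is bounded,
$$N\int f_N\,d\sigma=\frac{\gamma\omega}2N\log N+\gamma N\int_b^\infty\log\big(\sqrt{2\pi}\,c_\beta(\lambda-b)\big)\,d\sigma+O(\sqrt N). \tag{21}$$
For the semicircle law on $[-2,2]$, $\int\rho\log\rho=\frac12-\log2\pi$. So (a) follows from (19)–(21), once we show that the expectation in (20) equals $\exp(-N\int f_N\,d\sigma+o(N))$.

Let $\sigma_N=\frac1N\sum\delta_{\lambda_j}$, $\nu=\sigma_N-\sigma$ and $\Omega=W-2L-\ell\ge0$. Put
$$\|\nu\|^2=-\iint\log\big|x-y+\tfrac iN\big|\,d\nu(x)\,d\nu(y)=\int_0^\infty e^{-s/N}|\hat\nu(s)|^2\,\frac{ds}s .$$
We have $-\log|x|\ge-\log|x+i/N|$. Also $L(x+i/N)=L(x)+O(1/N)$, because $G$ is bounded. Therefore
$$-\sum_{i\ne j}\log|\lambda_i-\lambda_j|+N\sum_jW(\lambda_j)\ge N^2\Big(\min I_W+\|\nu\|^2+\int\Omega\,d\sigma_N\Big)-CN\log N .$$

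Let $\mathcal G=\{\|\nu\|^2+\int\Omega\,d\sigma_N\le N^{-1/2}\}$. The last inequality and (19) give, for large $N$,
$$\mathbb P_W(\mathcal G^c)\le e^{CN\log N-\beta N^{3/2}/4}\Big(\int e^{-\beta N\Omega/4}\,d\lambda\Big)^N\le e^{-\beta N^{3/2}/8}.$$
The integrand in (20) is at most $1$, so $\mathcal G^c$ contributes negligibly.

On $\mathcal G$ we have $\max|\lambda_j|\le CN^{1/4}$, since $\Omega$ grows quadratically. Esseen's smoothing inequality bounds the Kolmogorov distance between $\sigma_N$ and $\sigma$ by
$$C\int_0^N|\hat\nu(s)|\,\frac{ds}s+\frac CN\le CN^{-1/4}\sqrt{\log N}.$$
Here we used $|\hat\nu(s)|\le CN^{1/4}s$ for $s\le1/N$, and the Cauchy–Schwarz inequality for $s\ge1/N$.

The total variation of $f_N$ on $|\lambda|\le CN^{1/4}$ is $O(\log N)$. Hence $\sum f_N(\lambda_j)=N\int f_N\,d\sigma+o(N)$ uniformly on $\mathcal G$. By Lemma 5, also $\Pi e^{\mathcal H}=e^{o(N)}$ uniformly on $\mathcal G$. This proves (a). ∎

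### 6.3 Proof of (b) and (c)

Assume that $b\to2$ and that $\sqrt N(b-2)$ is bounded above. Let $\sigma_0$ be the semicircle law on $[-2,2]$, and put
$$\mathcal E_N=N\int h_N\,d\sigma_0,\qquad\delta=(2-b)_++N^{-1/2}.$$
The density of $\sigma_0$ at $2-s$ is asymptotic to $\sqrt s/\pi$ as $s\downarrow0$, and $H(t)\sim t^2/2$ as $t\to\infty$. It follows that $\mathcal E_N\asymp N^2\delta^{7/2}\ge N^{1/4}$. It also follows that $-\mathcal E_N$ is asymptotic to the right side of (b) or (c) in the respective regime. So it suffices to prove that $-\log P_N\sim\mathcal E_N$.

**Lower bound on $P_N$.** By rigidity [BEY], with probability tending to one, every ordered eigenvalue lies within $N^{-3/5}$ of its semicircle quantile. On this event $\mathcal H$ lies between the two numbers $N\int h_N(\lambda\pm2N^{-3/5})\,d\sigma_0$.

Now $H(t+O(N^{-1/10}))=(1+o(1))H(t)$ uniformly for $t\ge-\log N$, and smaller $t$ contribute $o(1)$. So $\mathcal H=(1+o(1))\mathcal E_N$ on the rigidity event. The error in Lemma 5 is $O(\log^2N+\sqrt N\delta\log N)=o(\mathcal E_N)$ there. Hence $P_N\ge e^{-(1+o(1))\mathcal E_N}$.

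**Upper bound on $P_N$.** By [DE], we may realise $\lambda$ as the spectrum of a real symmetric tridiagonal matrix $J$, with positive off-diagonal entries and density proportional to
$$\prod_{i<N}J_{i,i+1}^{\beta(N-i)-1}\,e^{-\beta N\operatorname{Tr}J^2/4}.$$
This law is strongly log-concave with constant $\beta N/2$ in the Hilbert–Schmidt norm. Maurey's consequence of the Prékopa–Leindler inequality (see [BoL]) gives, for every measurable set $\mathcal A$,
$$\mathbb E\exp\Big(\frac{\beta N}8\operatorname{dist}(J,\mathcal A)^2\Big)\le\frac1{\mathbb P(\mathcal A)}. \tag{22}$$

Fix $\varepsilon>0$. Let $\mathcal A$ be the set on which $\mathcal H\ge(1-\varepsilon)\mathcal E_N$, all $|J_{ii}|\le N^{-1/4}$, and all $J_{i,i+1}\le1+N^{-1/4}$. Then $\mathbb P(\mathcal A)\to1$.

The function $\mathcal H(J)=\operatorname{Tr}h_N(J)$ is convex. The matrix $h_N'(J)$ is positive semidefinite, so its tridiagonal part has squared norm at most $3\sum_ih_N'(J)_{ii}^2$. Thus, for tridiagonal $J$ and $J'$,
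$$\mathcal H(J')\ge\mathcal H(J)-\frac6{\beta N}\sum_ih_N'(J)_{ii}^2-\frac{\beta N}8\|J'-J\|^2. \tag{23}$$

Let $J\in\mathcal A$, and let $\nu_i$ be its spectral measure at the $i$-th basis vector. Fix a large integer $n$. Counting paths gives $(J^{2n})_{ii}\le\binom{2n}n+o(1)$, uniformly in $i$. By Markov's inequality, $\nu_i([2-\frac1n,\infty))\le3/\sqrt n$ for large $N$.

Since $h_N\ge0$ and $h_N''\le\beta\kappa N/2$, we have $(h_N')^2\le\beta\kappa Nh_N$. Split the integral $h_N'(J)_{ii}=\int h_N'\,d\nu_i$ at $2-\frac1n$ and apply the Cauchy–Schwarz inequality to the upper part. This gives
$$h_N'(J)_{ii}^2\le\frac{6\beta\kappa N}{\sqrt n}\,h_N(J)_{ii}+2h_N'\big(2-\tfrac1n\big)^2 .$$
The last term is exponentially small in $N$, because $b\to2$.

Insert this bound into (23) and take the infimum of $\|J'-J\|$ over $J\in\mathcal A$. Then (22) gives
$$P_N\le\mathbb Ee^{-\mathcal H}\le2\exp\Big\{-\Big(1-\frac{36\kappa}{\sqrt n}\Big)(1-\varepsilon)\mathcal E_N\Big\}$$
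for large $N$. Letting $n\to\infty$ and $\varepsilon\to0$ completes the proof. ∎
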